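\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{observation}{Observation}

\title{Bufferless Packet Routing in $O(\text{Congestion}+\text{Dilation})$ Steps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In bufferless (or hot-potato) routing, a packet that has entered the network must cross a link in every step until it is delivered. Leighton, Maggs and Rao (Combinatorica, 1994) proved that, \emph{with} buffers, packets whose paths have congestion $C$ and dilation $D$ can be delivered in $O(C+D)$ steps. Without buffers, the best bound we know of for arbitrary networks is $O((C+D)\log^3(n+N))$, for $n$ nodes and $N$ packets. It is due to Busch, Magdon-Ismail and Mavronicolas (SIAM J.\ Comput., 2007).

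We close this gap. The following hold in every undirected network.
\begin{itemize}
\item There is a bufferless schedule of length $O(C+D)$ in which every packet only moves back and forth along its own path.
\item If packets may leave their paths, then $O(C+D)$ steps suffice even when no packet may wait at its source and all links are full from the start.
\item In the latter setting, a randomized protocol with local control needs $O((C+D+\log n)\log n\log\log n)$ steps, which is less than the previous centralized bound.
\end{itemize}
The first two schedules can be found in expected polynomial time. Consequently, minimum-makespan bufferless routing has a constant-factor approximation algorithm, and unlimited buffers speed up batch routing by at most a constant factor.
\end{abstract}

\section{Introduction}

We consider the delivery of a batch of $N$ packets in a synchronous network, given as an undirected graph $G$ with $n$ nodes. In one step, each edge can carry one packet in each direction. Every packet $p$ comes with a simple path $P_p$ from its source to its destination. The \emph{congestion} $C$ is the largest number of paths that contain a common edge, and the \emph{dilation} $D$ is the largest length of a path. Sending the packets along these paths takes at least $\max\{C/2,D\}$ steps.

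Leighton, Maggs and Rao~\cite{LMR} showed that $O(C+D)$ steps are always enough if packets can wait in buffers of constant size. Leighton, Maggs and Richa~\cite{LMRi} made this constructive. The buffers were later reduced in size~\cite{Sch}, down to a single packet per edge~\cite{Rot}.

In \emph{bufferless} routing, which goes back to Baran~\cite{Bar}, there are no buffers at all for packets in transit. The model is natural for optical networks, where a packet is easy to switch but hard to store. Removing the last buffer changes the problem: a packet that cannot advance must be sent somewhere else, and there it takes up a link that other packets need.

For a long time, near-optimal bufferless algorithms were known only for special networks. Busch, Magdon-Ismail and Mavronicolas~\cite{BMM} gave the first one for all networks and all batches. It is centralized and delivers the packets in
\[
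O\bigl((C+D)\log^3(n+N)\bigr)
\]
steps. To our knowledge this bound has not been improved. It leaves open whether any loss is necessary, that is, whether the theorem of Leighton, Maggs and Rao holds without buffers.

\subsection{Motivation and Contribution}

We show that it does. There are two common versions of the model, and we treat both. With \emph{free injection}, a packet may stay outside the network until a time chosen by the scheduler. With \emph{immediate start}, every packet leaves its source in the first step. The second version requires each node $v$ to be the source of at most $\deg(v)$ packets.

Our first result concerns free injection. Call a schedule \emph{confined} if every packet $p$ uses only edges of $P_p$, in either direction.

\begin{theorem}\label{thm:confined}
With free injection, every instance has a confined bufferless schedule of length $O(C+D)$ in which each packet $p$ spends $O(|P_p|)$ steps in the network. Such a schedule can be computed in expected polynomial time.
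\end{theorem}

Every confined schedule takes at least $\max\{C/2,D\}$ steps, so the bound is tight up to a constant factor on every instance. Moving backwards is essential. If packets may only move forward, then the optimum can exceed $C+D$ by a polynomial factor~\cite{BMMS}.

Our second result removes the waiting at the sources as well.

\begin{theorem}\label{thm:immediate}
With immediate start, every instance has a bufferless schedule of length $O(C+D)$. Such a schedule can be computed in expected polynomial time.
\end{theorem}

These theorems also solve the problem in which only sources and destinations are given.

\begin{corollary}\label{cor:approx}
In both versions of the model, minimizing the length of a bufferless schedule admits a randomized constant-factor approximation algorithm. The optimum is within a constant factor of the optimum with unlimited buffers.
\end{corollary}

The schedules above are computed centrally. For our third result, the nodes share a clock and know the graph $G$ and a number $L$ with $C+D\le L\le n^3$. They know nothing about the packets of other nodes. A protocol has \emph{local control} if each node acts only on the headers of the packets it currently holds, on a log of its own past decisions, and on private random bits. Headers contain a path and $O(\log n)$ further bits. Nodes may send dummy packets over links that would otherwise be idle.

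\begin{theorem}\label{thm:local}
Let $G$ be connected and $n$ sufficiently large. With immediate start, there is a bufferless protocol with local control that delivers all packets within $O((L+\log n)\log n\log\log n)$ steps with probability at least $1-1/n$.
\end{theorem}

Table~\ref{tab} compares these bounds with earlier ones.

\begin{table}[ht]
\centering
\begin{tabular}{lllll}
\toprule
buffers & start & control & number of steps & reference\\
\midrule
constant size & free & central & $O(C+D)$ & \cite{LMR,Rot}\\
none & free & central & $O((C+D)\log^3(n+N))$ & \cite{BMM}\\
\midrule
none & free & central & $O(C+D)$, confined & Thm.~\ref{thm:confined}\\
none & immediate & central & $O(C+D)$ & Thm.~\ref{thm:immediate}\\
none & immediate & local & $O((C+D+\log n)\log n\log\log n)$ & Thm.~\ref{thm:local}\\
\bottomrule
\end{tabular}
\caption{Routing in arbitrary undirected networks. The last row takes $L=O(C+D)$.}
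\label{tab}
\end{table}

Busch et al.~\cite{BMM} emulate buffers by regions of the network whose size grows with the instance. For Theorem~\ref{thm:confined}, we instead let a packet wait in a \emph{bay}, which consists of two consecutive edges of its own path. The packet bounces from the middle node of the bay along either edge and back. Another packet passing through can block only one of these two bounces at a time, so it never has to slow down.

To give all waiting packets disjoint bays, we need a timetable that has low congestion in windows of constant length and in which every packet advances at nearly constant speed. We obtain it by repeated use of the local lemma, following~\cite{LMR,Rot}. Our random delays vary slowly along each path and yet are uniformly distributed at every edge.

For Theorems~\ref{thm:immediate} and~\ref{thm:local}, we use the fact that bufferless steps in an undirected network can be undone. A packet pushes its way through the others and trades places with a packet that is not currently being routed. The pushing is then reversed, but the trade is not. This is the compute-and-uncompute idea of Bennett~\cite{Ben}. Our constants are large, and we have not tried to optimize them.

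\medskip\noindent\textbf{Related Work.}
Hot-potato routing has been analyzed on meshes, tori and hypercubes~\cite{FR,NS} and on vertex-symmetric networks~\cite{MS}. The case in which packets never turn back or leave their paths is known as direct routing~\cite{BMMS}. With buffers, Ostrovsky and Rabani~\cite{OR} achieved $O(C+D+\log^{1+\varepsilon}N)$ steps under local control. Srinivasan and Teo~\cite{ST} gave a constant-factor approximation algorithm for routing with buffers when the paths are not given, and Corollary~\ref{cor:approx} is the bufferless counterpart of their result.

\section{Preliminaries}

Graphs are simple, and every path $P_p$ has length $\ell_p\ge1$. Step $t$ lasts from time $t-1$ to time $t$. A \emph{bufferless schedule} gives each packet an injection time and a walk from its source to its destination, which the packet follows at one edge per step. No two packets may cross the same edge in the same direction in the same step. A packet is removed when it first reaches its destination. The \emph{length} of the schedule is the time of the last delivery.

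We use two standard Chernoff bounds. If $X$ is a sum of independent $0/1$ variables and $\mathbf E[X]\le\mu$, then
\[
\Pr[X\ge(1+\gamma)\mu]\le \mathrm e^{-\gamma^2\mu/3}\quad(0<\gamma\le1),
\qquad
\Pr[X\ge t]\le(\mathrm e\mu/t)^t\quad(t\ge\mu).
\]
We also need the constructive form of the Lov\'asz local lemma and a result on choosing paths.

\begin{proposition}[Moser and Tardos~\cite{MT}]\label{prop:lll}
Consider finitely many bad events, each determined by some of a finite set of independent random variables. Suppose that each event has probability at most $\pi$ and shares a variable with at most $d$ events, itself included. If $\mathrm e\pi d\le1$, then some assignment avoids all bad events. If variables can be sampled and events checked in polynomial time, then such an assignment can be found in expected time polynomial in the numbers of variables and events.
\end{proposition}

\begin{proposition}[Srinivasan and Teo~\cite{ST}]\label{prop:st}
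Given a graph and source-destination pairs, one can find in polynomial time connecting paths for which $C+D$ is within a constant factor of the minimum.
\end{proposition}

Corollary~\ref{cor:approx} follows from Proposition~\ref{prop:st} and Theorems~\ref{thm:confined} and~\ref{thm:immediate}. Indeed, take any schedule of length $T$, with or without buffers. Erasing the cycles from its walks leaves simple paths with $C\le2T$ and $D\le T$. The paths found by Proposition~\ref{prop:st} therefore have $C+D=O(T)$, and we schedule them using the appropriate theorem.

The following partition is standard. Regions of this kind are also used in~\cite{BMM}.

\begin{lemma}\label{lem:regions}
The edges of a connected graph with at least $k\ge1$ edges can be partitioned, in polynomial time, into connected subgraphs, called \emph{regions}, that have between $k$ and $3k$ edges each.
\end{lemma}

\begin{proof}
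Take a rooted spanning tree, and attach every other edge to one of its ends as a pendant edge. It suffices to partition the resulting tree. While it has more than $3k$ edges, take a lowest node with at least $k$ edges below it. Each branch at this node has at most $k$ edges. Hence some union of branches has between $k$ and $2k$ edges, and we cut it off as a region. What remains is a tree with more than $k$ edges. The final tree is the last region.
\end{proof}

\section{Confined Schedules with Free Injection}\label{sec:confined}

In this section we prove Theorem~\ref{thm:confined}. Let $\rho=1/1000$, and let $K$ be a sufficiently large absolute constant that is a power of two.

\subsection{Smooth Timetables}

A \emph{crossing} of an edge $e$ is a pair $(p,i)$ such that $e$ is the $i$-th edge of $P_p$. Since paths are simple, different crossings of $e$ belong to different packets. A \emph{timetable} assigns a real number $\tau(p,i)\ge0$ to every crossing.

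\begin{lemma}\label{lem:timetable}
In expected polynomial time one can find a timetable such that
\begin{enumerate}[label=(\alph*),nosep]
\item all times are $O(C+D)$;
\item $1/2\le\tau(p,i+1)-\tau(p,i)\le3/2$ for all $p$ and all $1\le i<\ell_p$;
\item every edge has at most $\rho K$ crossings with times in any interval $[a,a+K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\rho_s=\frac\rho2(1+s^{-1/4})$, so that $\rho/2\le\rho_s\le\rho$ for $s\ge1$. Call a timetable \emph{$s$-balanced} if every edge has at most $\rho_s s$ crossings in every interval $[a,a+s)$ with $a\in\mathbb R$. Let $s_0$ be the least power of two that is at least $\max\{K,2C/\rho\}$. The timetable $\tau(p,i)=i$ is $s_0$-balanced, because each edge has at most $C$ crossings in total.

For $s=s_0,s_0/2,\dots,2K$, we turn an $s$-balanced timetable into an $(s/2)$-balanced one by adding delays $X(p,i)$ with
\begin{equation}\label{eq:delay}
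0\le X(p,i)\le s,\qquad |X(p,i+1)-X(p,i)|\le 2/s .
\end{equation}
This proves the lemma. The final times are at most $D+2s_0$, each difference in (b) is within $2/K$ of $1$, and a $K$-balanced timetable satisfies (c).

\emph{The delays.} For every packet $p$, take independent variables $U_{p,b}$, $b=-1,0,1,\dots$, uniform on the multiples of $1/(8s)$ in $[0,1)$. Write $i/s^2=b+x$ with $b$ an integer and $0\le x<1$, and set
\[
\varphi(p,i)=(1-x)\,U_{p,b-1}+U_{p,b}+x\,U_{p,b+1},
\qquad
X(p,i)=2s\cdot\operatorname{dist}\bigl(\varphi(p,i),\mathbb Z\bigr).
\]
As a function of a real variable $i$, the value $\varphi(p,i)$ is continuous and piecewise linear, with slopes of absolute value at most $1/s^2$. This gives~\eqref{eq:delay}.

\emph{Expected loads.} Fix an edge $e$ and an interval $I$. Suppose for a moment that the variables are uniform on all of $[0,1)$. Since $U_{p,b}$ has coefficient $1$, the value $\varphi(p,i)$ is then uniform modulo $1$, and $X(p,i)$ is uniform on $[0,s]$. The expected number of crossings of $e$ whose new time lies in $I$ is thus
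\[
\frac1s\int_I\#\{\text{crossings of $e$ with old time in }[y-s,y)\}\,dy\;\le\;\rho_s|I|.
\]
Rounding the variables down to multiples of $1/(8s)$ changes each delay by at most $1/2$. For the actual variables, the expectation is therefore at most $\rho_s(|I|+1)$.

\emph{Bad events.} For each edge $e$ and integer $a$, consider the event that more than $\rho_{s/2}\,s/2$ crossings of $e$ receive a time in $[a,a+s/2+1)$. We keep only the polynomially many events that can occur. If none of them occurs, then the new timetable is $(s/2)$-balanced.

The count in question is a sum of independent $0/1$ variables with mean at most $\mu=\rho_s(s/2+2)$. Let $\gamma=s^{-1/4}/24$. We have
\[
\rho_{s/2}-\rho_s=\tfrac\rho2\,(2^{1/4}-1)\,s^{-1/4}\ge2\gamma\rho_s ,
\]
and hence $\rho_{s/2}\,s/2\ge(1+\gamma)\mu$, as $s\ge2K$ is large. Since $\mu\ge\rho s/4$, each bad event has probability at most $\exp(-\rho\sqrt s/6912)$.

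The crossings that can land in $[a,a+s/2+1)$ have old times in an interval of length $2s$. So at most $2\rho s\le s$ crossings are relevant to an event, and each of them depends on three variables. Each variable affects at most $3s^2$ crossings, and each crossing is relevant to at most $2s$ events. Thus every event shares a variable with at most $18s^4$ events. If $K$ is large enough, Proposition~\ref{prop:lll} applies for every $s\ge2K$.
\end{proof}

\subsection{Algorithm}

Fix a timetable as in Lemma~\ref{lem:timetable}. The \emph{phase} of a crossing $(p,i)$ is $\lfloor\tau(p,i)/K\rfloor$. The edges that $p$ crosses in phase $h$ form a subpath $S(p,h)$ of $P_p$, which we call a \emph{segment}. Let $\alpha_p$ be the phase of the first crossing of $p$. Let $\omega_p$ be the maximum of $\alpha_p+1$ and the phase of its last crossing. Lemma~\ref{lem:timetable} gives the following.

\begin{observation}\label{obs:segments}
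Each segment has at most $2K$ edges, and each edge lies in at most $\rho K$ segments of any one phase. If $\alpha_p<h<\omega_p$, then $S(p,h)$ has at least $K/2$ edges and contains neither the first nor the last edge of $P_p$.
\end{observation}

\begin{definition}
For $\alpha_p<h<\omega_p$, a \emph{bay} of $p$ in phase $h$ is a subpath of $S(p,h)$ with two edges. Its middle node is its \emph{center}.
\end{definition}

We first choose the bays. In this section, the cells in the next lemma are single edges. Larger cells are needed in Section~\ref{sec:immediate}.

\begin{lemma}\label{lem:bays}
Let the edges of $G$ be partitioned into cells of at most six edges. In expected polynomial time one can choose a bay $B(p,h)$ for all $p$ and all $\alpha_p<h<\omega_p$ with the following property. If $p\ne p'$ and $|h-h'|\le1$, then no cell contains both an edge of $B(p,h)$ and an edge of $B(p',h')$.
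\end{lemma}

\begin{proof}
In each relevant segment, fix $q=K/4$ edge-disjoint candidate bays, and pick one uniformly and independently. For every pair of candidates that violates the condition, there is a bad event that both are picked. It has probability $q^{-2}$.

The candidates for $(p,h)$ have $K/2$ edges in total, so the cells that they meet contain at most $3K$ edges. Each of these edges lies in at most $3\rho K$ candidates of the phases $h-1$, $h$ and $h+1$. Hence each variable occurs in at most $9\rho K^2=144\rho q^2$ events. An event has two variables, and $288\,\mathrm e\rho<1$, so Proposition~\ref{prop:lll} applies.
\end{proof}

The \emph{stops} of packet $p$ are its source $z(p,\alpha_p)$, its destination $z(p,\omega_p)$, and, for $\alpha_p<h<\omega_p$, the center $z(p,h)$ of $B(p,h)$. The schedule consists of rounds $h=0,1,2,\dots$. Packet $p$ \emph{takes part} in round $h$ if $\alpha_p\le h<\omega_p$. In that round it travels from $z(p,h)$ to $z(p,h+1)$ within its \emph{territory}
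\[
T(p,h)=S(p,h)\cup S(p,h+1).
\]

Two packets that take part in a round are \emph{neighbors} if their territories share an edge. A territory has at most $4K$ edges, and an edge lies in at most $2\rho K\le K$ territories of the round. So every packet has at most $4K^2$ neighbors. We greedily color the packets of each round with $\chi=16K^4+1$ colors such that two packets get different colors if they are neighbors or have a common neighbor. Each round consists of $\chi$ \emph{slots}, one for each color, and each slot has $4K+3$ steps. Packets move in two ways.

\medskip\noindent\textbf{Runs.}
In the slot of its color, packet $p$ moves from $z(p,h)$ to $z(p,h+1)$ along $P_p$ without interruption. For its first run, $p$ is injected at the beginning of the slot. Every later run starts at the beginning of the slot or one step later, whichever makes the time since the end of the previous run even.

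\medskip\noindent\textbf{Bounces.}
We divide the stay of $p$ at a center $z(p,h)$ into pairs of consecutive steps. In each pair, $p$ leaves the center along an edge of $B(p,h)$ and returns along the same edge. The edge is chosen so that this bounce collides with no run.

\subsection{Analysis}

\begin{lemma}\label{lem:bounce}
For every bounce, at least one of the two edges of the bay can be chosen.
\end{lemma}

\begin{proof}
Let $p$ bounce from $v=z(p,h)$ in steps $t+1$ and $t+2$. No run uses the last two steps of a slot. Hence all runs that move in step $t+1$ or $t+2$ belong to one slot, and this slot lies in round $h-1$ or round $h$. Packet $p$ takes part in both rounds, and in both its territory contains $B(p,h)$. Every other packet whose run in this slot uses an edge of $B(p,h)$ is therefore a neighbor of $p$. The neighbors of $p$ have distinct colors, so there is at most one such run.

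This run blocks an edge $f$ of the bay only if it leaves $v$ along $f$ at time $t$, or arrives at $v$ along $f$ at time $t+2$. It follows a simple path, so it is at $v$ at no more than one time. Thus it blocks at most one edge.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:confined}]
We check that there are no collisions. Simultaneous runs have the same color, so their territories are edge-disjoint. Packets that bounce during the same step of round $h$ use bays of phases $h$ or $h+1$, and these are edge-disjoint by Lemma~\ref{lem:bays}. Bounces avoid runs by Lemma~\ref{lem:bounce}.

After its injection, every packet moves in every step and stays on its path. By Observation~\ref{obs:segments}, it reaches its destination only at the end of its last run. Each round has $\chi(4K+3)=O(1)$ steps, and there are $O(C+D)$ rounds by Lemma~\ref{lem:timetable}(a). By Lemma~\ref{lem:timetable}(b), packet $p$ takes part in at most $3\ell_p/(2K)+1=O(\ell_p)$ of them. The construction takes expected polynomial time.
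\end{proof}

\section{Schedules with Immediate Start}\label{sec:immediate}

We now prove Theorem~\ref{thm:immediate}. All links may be occupied, so there need not be any room for bays. We first develop an operation that moves selected packets through a full network.

\subsection{Passes}

A \emph{port} is a pair $(v,e)$ of a node $v$ and an edge $e$ incident to it. Give each packet its own \emph{home port} at its source, and put dummies on all other ports. Packets and dummies are called \emph{tokens}. There are two operations on tokens.
\begin{itemize}[nosep]
\item A \emph{switch} permutes the tokens among the ports of each node. It takes no time.
\item A \emph{move} sends the token at $(v,e)$ to $(w,e)$, for all ports $(v,e)$ at once, where $e=vw$. It takes one step.
\end{itemize}
Every sequence of these operations obeys the rules of bufferless routing. When a packet reaches its destination, we replace it by a dummy that continues in its role. So it suffices to make every packet visit its destination. Since a move is its own inverse, we have the following.

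\begin{observation}\label{obs:undo}
Any sequence of operations can be undone in the same number of steps, by performing it in reverse order with every switch inverted.
\end{observation}

We will route the packets in groups. A packet of the current group is \emph{active} until our procedure has taken it to its destination. All other tokens are \emph{passive}.

In a \emph{pass} with parameter $M$, some active tokens are designated as \emph{runners}. The port that a runner occupies when the pass begins is its \emph{starting port}, and the edge of this port is its \emph{starting edge}. Each runner has
\begin{itemize}[nosep]
\item a \emph{territory}, which is a connected subgraph containing its starting edge;
\item a \emph{goal} in the territory, which is either a \emph{target edge} or its destination;
\item an even \emph{start time}, counted from the beginning of the pass.
\end{itemize}
Its \emph{route} is a shortest path in the territory from the node of its starting port to the goal. For a target edge, the route ends at the nearer end of that edge, so it does not contain the edge. We require that the start time plus the length of the route is less than $M$. The runner is \emph{planned} to follow the route from its start time on, at one edge per step.

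When the pass begins, each token notes its current port on a \emph{ticket}. At each time $t=0,\dots,M-1$, every node $v$ performs the following three actions, and then a move takes place.
\begin{enumerate}
\item A runner at $v$ with start time $t$ sets off if it is at its starting port. Otherwise it gives up.
\item The runners that complete their routes at $v$ at this time stop, and are handled one after another. If the goal is the destination, the runner \emph{succeeds}. If the goal is an edge $g$, the runner inspects the token at $(v,g)$. If that token is passive and its ticket names a port of $g$, then the two exchange both their ports and their tickets, and the runner \emph{succeeds}.
\item For each edge $e$ that some runner under way at $v$ needs next, one such runner takes the port $(v,e)$, and the other runners that need $e$ give up. Every remaining token keeps its port, unless that port was taken. In that case it receives one of the vacated ports.
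\end{enumerate}
After these $M$ steps, we undo the moves and the switches of action~3 in reverse order. The exchanges of action~2 are not undone. The whole pass takes $2M$ steps. Runners that succeeded at their destination become passive after the pass.

\begin{lemma}\label{lem:pass}
After a pass, each successful runner with a target edge is at a port of that edge. Every other active token is at the port where it began. Moreover, a runner $p$ succeeds if all of the following hold.
\begin{enumerate}[label=(\roman*),nosep]
\item If $p$ has a target edge, then both tokens on that edge are passive when the pass begins.
\item Neither the starting edge nor the target edge of $p$ lies in the territory of another runner.
\item No other runner is planned to cross an edge in the same step as $p$ crosses it.
\end{enumerate}
\end{lemma}

\begin{proof}
An exchange in action~2 leaves both tickets at the ports where they were. Thus tickets are transported only by the operations that are later undone, and each ticket ends at the port that it names. An active token changes its ticket only when it succeeds, and it then receives a ticket for its target edge. This proves the first two statements.

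Now assume (i)--(iii). By (ii), no other runner takes a port of the starting edge of $p$. So $p$ crosses this edge back and forth until its start time. That time is even, so $p$ is then at its starting port and sets off. Runners under way follow their plans, so by (iii), $p$ obtains every port that it needs and completes its route.

Suppose that $p$ has a target edge $g$. No route contains $g$, no runner starts on $g$, and no other runner has $g$ as its target. The two passive tokens that began on $g$ therefore stay on $g$, with their tickets, until $p$ arrives. One of them is at the port that $p$ inspects, and $p$ succeeds.
\end{proof}

\subsection{Algorithm and Analysis}

\begin{proof}[Proof of Theorem~\ref{thm:immediate}]
We treat the components of $G$ in parallel. A component with at most one edge is trivial, so assume that $G$ is connected and has at least two edges. Apply Lemma~\ref{lem:regions} with $k=2$, and number the at most twelve ports of each region. For $j=1,\dots,12$, \emph{group $j$} consists of the packets whose home port has number $j$.

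We show how to make all packets of one group visit their destinations in $O(C+D)$ steps. We then undo the entire sequence, exchanges included, by Observation~\ref{obs:undo}. This returns every token to its initial port, and we continue with the next group.

Fix a group. Each region contains at most one of its home ports and has at least two edges. So in each region we can fix a \emph{parking edge} that carries no home port of the group. Apply Lemmas~\ref{lem:timetable} and~\ref{lem:bays} to the paths of the group, with the regions as cells. Let $\sigma(p,\alpha_p)$ be the edge of the home port of $p$. For $\alpha_p<h<\omega_p$, let $\sigma(p,h)$ be the parking edge of the region that contains the first edge of $B(p,h)$.

Again we proceed in rounds. Packet $p$ is at its home port between passes until round $\alpha_p$. For $\alpha_p\le h<\omega_p$, it begins round $h$ on the edge $\sigma(p,h)$. Its goal in this round is the edge $\sigma(p,h+1)$, or its destination if $h+1=\omega_p$. If $\sigma(p,h+1)=\sigma(p,h)$, then it has nothing to do. Its territory is $T(p,h)$ together with the regions of $\sigma(p,h)$ and, if it is defined, $\sigma(p,h+1)$. This is a connected subgraph with at most $4K+12$ edges.

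An edge lies in at most $2\rho K$ of the paths $T(p,h)$. Its region is added to at most two territories: one because of a home port and, by Lemma~\ref{lem:bays}, one because of a bay. Hence we can color the packets of the round with $O(1)$ colors such that packets of the same color have edge-disjoint territories. For each color we perform one pass, with $M=4K+13$ and all start times equal to $0$.

Conditions (ii) and (iii) of Lemma~\ref{lem:pass} hold because the territories are edge-disjoint. For (i), consider an active token $p'\ne p$ at the beginning of a pass of round $h$. Either $p'$ is at its home port, which is not on a parking edge, or it is in a region met by its bay of phase $h$ or $h+1$. By Lemma~\ref{lem:bays}, this is not the region of $\sigma(p,h+1)$. Packet $p$ itself is not on its target edge either. So all runners succeed.

Each round takes $O(1)$ steps, and there are $O(C+D)$ rounds.
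\end{proof}

\section{A Protocol with Local Control}

In this section we prove Theorem~\ref{thm:local}. A pass already has local control. Actions 1--3 depend only on the headers of the tokens at a node, and a node can undo its switches from its log. It remains to replace the local lemma and the colorings. We use regions of logarithmic size, and we resolve contention by the standard method of repeated random trials with increasing probabilities.

\subsection{Protocol}

Let $\lambda$ be the least power of two that is at least $100\ln n$. All nodes compute the same partition of $G$ into regions with between $\lambda$ and $3\lambda$ edges, by Lemma~\ref{lem:regions}. Independently and uniformly, each packet $p$ chooses one of $100$ groups and a delay $\delta_p\in\{0,\dots,L-1\}$. The groups are routed one after another. After each group, all operations are undone as in Section~\ref{sec:immediate}.

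A group is routed in rounds $h=0,\dots,\lceil2L/\lambda\rceil$. For a packet $p$ of the group, let $x_p(h)=h\lambda-\delta_p$. Its \emph{anchor} $a(p,h)$ is the edge of its home port if $x_p(h)\le0$, and edge number $x_p(h)$ of $P_p$ if $1\le x_p(h)\le\ell_p$. It is undefined if $x_p(h)>\ell_p$. We aim to maintain the following invariant.
\begin{quote}
At the beginning of round $h$, packet $p$ is active exactly if $a(p,h)$ is defined, and in that case it is at a port in the region of $a(p,h)$.
\end{quote}
The invariant holds for $h=0$. No anchor is defined after the last round, so if the invariant holds then, the whole group has been delivered.

Packet $p$ is \emph{due} in round $h$ if $x_p(h)\le\ell_p$ and $x_p(h+1)\ge1$. Its \emph{stretch} consists of the edges of $P_p$ with numbers in $(x_p(h),x_p(h+1)]$. Its territory is the stretch together with the regions of $a(p,h)$ and, if it is defined, $a(p,h+1)$. The territory is connected and has at most $7\lambda$ edges. If $a(p,h+1)$ is undefined, then the territory contains the destination of $p$. A due packet is \emph{pending} until it succeeds in a pass of this round.

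The round has stages $k=\lambda,\lambda/2,\dots,2,1$. Each stage consists of $1000\lambda$ passes with $M=9\lambda$. In each pass of stage $k$, every pending packet independently becomes a runner with probability
\[
\beta=\frac1{20k}.
\]
A runner $p$ chooses its start time uniformly from $\{0,2,\dots,2\lambda-2\}$. Its goal is a uniformly random edge of the region of $a(p,h+1)$, or its destination if that anchor is undefined. Routes are determined by a fixed tie-breaking rule, so every node can recompute them from the headers.

\subsection{Analysis}

\begin{lemma}\label{lem:sparse}
With probability $1-O(n^{-5})$, the following holds for every group and every $h$. Each region contains the anchors $a(p,h)$ of at most $\lambda/3$ packets, and each edge lies in at most $\lambda/3$ stretches of round $h$.
\end{lemma}

\begin{proof}
Fix a group and a value of $h$. A region has at most $6\lambda$ home ports, and its edges have at most $3\lambda C$ crossings. A given crossing is the anchor of its packet for at most one value of the delay. The expected number of anchors in the region is therefore at most
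\[
\frac1{100}\Bigl(6\lambda+\frac{3\lambda C}{L}\Bigr)\le0.09\lambda .
\]
Likewise, the expected number of stretches that contain a given edge is at most $C\lambda/(100L)\le0.01\lambda$. Both counts are sums of independent $0/1$ variables, one for each packet. So each exceeds $\lambda/3$ with probability at most $(0.27\mathrm e)^{\lambda/3}\le \mathrm e^{-\lambda/10}\le n^{-10}$. As $L\le n^3$, there are $O(n^5)$ counts to consider.
\end{proof}

Assume from now on that the conclusion of Lemma~\ref{lem:sparse} holds, and consider a round that begins with the invariant. Every edge then lies in the territories of at most $\lambda$ due packets. Between passes, each active packet $p$ is in the region of $a(p,h)$ or of $a(p,h+1)$. So every region holds at most $2\lambda/3$ active tokens, and at least one third of its edges carry two passive tokens.

\begin{lemma}\label{lem:halve}
Suppose that, when stage $k$ begins, every edge lies in the territories of at most $k$ pending packets. Then with probability at least $1-n^2\mathrm e^{-3\lambda}$, every edge lies in the territories of at most $k/2$ pending packets when the stage ends.
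\end{lemma}

\begin{proof}
Fix an edge and a set $A$ of $\lfloor k/2\rfloor+1$ pending packets whose territories contain it. There are at most $2^\lambda$ such sets for each edge. Condition on the history up to a pass at whose beginning all of $A$ is still pending. We show that some packet of $A$ succeeds in this pass with probability at least $1/240$.

Let $p\in A$. With probability at least $\beta/3$, it becomes a runner and satisfies condition (i) of Lemma~\ref{lem:pass}. Fix such a choice of its goal and start time. The choices of the other packets are independent of it, and we bound three events.
\begin{itemize}
\item Another packet of $A$ becomes a runner with probability at most $k\beta$.
\item Condition (ii) fails with probability at most $2k\beta$.
\item Condition (iii) fails with probability at most $7k\beta$. Indeed, the route of $p$ has at most $7\lambda$ edges, and each lies in the territories of at most $k$ other pending packets. Such a packet becomes a runner with probability $\beta$. Given its route, at most one of its $\lambda$ start times makes it cross that edge in the same step as $p$.
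\end{itemize}
These bounds add up to $10k\beta=1/2$. So with probability at least $\beta/6$, packet $p$ is the only runner from $A$ and succeeds. For different $p\in A$ these events are disjoint, so one of them occurs with probability at least $|A|\beta/6\ge1/240$.

It follows that all of $A$ stays pending throughout the stage with probability at most $(1-1/240)^{1000\lambda}\le \mathrm e^{-4\lambda}$. A union bound over the edges and the sets $A$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Apply Lemma~\ref{lem:halve} to the stages of a round in turn. If none of them fails, then no packet is pending after stage $k=1$, and by Lemma~\ref{lem:pass} the invariant holds for the next round. The protocol has $O(n^3\log\lambda)$ stages in total, and $\mathrm e^{-3\lambda}\le n^{-300}$. Together with Lemma~\ref{lem:sparse}, all packets are delivered with probability at least $1-1/n$.

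A round consists of $O(\lambda\log\lambda)$ passes of $18\lambda$ steps each. There are $100$ groups with $O(L/\lambda+1)$ rounds each, and undoing a group doubles its time. The total number of steps is
\[
O\bigl((L+\lambda)\,\lambda\log\lambda\bigr)=O\bigl((L+\log n)\log n\log\log n\bigr).\qedhere
\]
\end{proof}

Theorems~\ref{thm:confined} and~\ref{thm:immediate} determine the time for centrally scheduled bufferless routing up to a constant factor. For local control a gap remains: we do not know whether $O(C+D)+\log^{O(1)}n$ steps can be achieved, as they can with buffers~\cite{OR}.

\begin{thebibliography}{99}
\small

\bibitem{Bar} P.~Baran. On distributed communications networks. \emph{IEEE Trans.\ Commun.\ Syst.}, 12, 1964.

\bibitem{Ben} C.~H. Bennett. Logical reversibility of computation. \emph{IBM J.\ Res.\ Dev.}, 17, 1973.

\bibitem{BMM} C.~Busch, M.~Magdon-Ismail, and M.~Mavronicolas. Universal bufferless packet switching. \emph{SIAM J.\ Comput.}, 37, 2007.

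\bibitem{BMMS} C.~Busch, M.~Magdon-Ismail, M.~Mavronicolas, and P.~Spirakis. Direct routing: algorithms and complexity. \emph{Algorithmica}, 45, 2006.

\bibitem{FR} U.~Feige and P.~Raghavan. Exact analysis of hot-potato routing. In \emph{Proc.\ FOCS}, 1992.

\bibitem{LMR} F.~T. Leighton, B.~M. Maggs, and S.~B. Rao. Packet routing and job-shop scheduling in $O(\text{congestion}+\text{dilation})$ steps. \emph{Combinatorica}, 14, 1994.

\bibitem{LMRi} F.~T. Leighton, B.~M. Maggs, and A.~W. Richa. Fast algorithms for finding $O(\text{congestion}+\text{dilation})$ packet routing schedules. \emph{Combinatorica}, 19, 1999.

\bibitem{MS} F.~Meyer auf der Heide and C.~Scheideler. Routing with bounded buffers and hot-potato routing in vertex-symmetric networks. In \emph{Proc.\ ESA}, 1995.

\bibitem{MT} R.~A. Moser and G.~Tardos. A constructive proof of the general Lov\'asz local lemma. \emph{J.\ ACM}, 57, 2010.

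\bibitem{NS} I.~Newman and A.~Schuster. Hot-potato algorithms for permutation routing. \emph{IEEE Trans.\ Parallel Distrib.\ Syst.}, 6, 1995.

\bibitem{OR} R.~Ostrovsky and Y.~Rabani. Universal $O(\text{congestion}+\text{dilation}+\log^{1+\varepsilon}N)$ local control packet switching algorithms. In \emph{Proc.\ STOC}, 1997.

\bibitem{Rot} T.~Rothvo\ss. A simpler proof for $O(\text{congestion}+\text{dilation})$ packet routing. In \emph{Proc.\ IPCO}, 2013.

\bibitem{Sch} C.~Scheideler. \emph{Universal Routing Strategies for Interconnection Networks}. LNCS 1390, Springer, 1998.

\bibitem{ST} A.~Srinivasan and C.-P. Teo. A constant-factor approximation algorithm for packet routing and balancing local vs.\ global criteria. \emph{SIAM J.\ Comput.}, 30, 2001.

\end{thebibliography}
\end{document}
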